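\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sol}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Ad}{Ad}
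\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Hyperbolas, prescribed area, and multiple recurrence in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Graham proved that every finite coloring of $\Z^2$ contains a monochromatic axis-parallel right triangle whose area depends only on the number of colors. He asked whether this extends to other configurations. We determine all lattice configurations to which it extends. A \emph{copy of scale $N$} of a finite set $P\subseteq\Z^2$ is a translate of $\{(sa,tb):(a,b)\in P\}$ with $s,t\in\N$ and $st=N$.
\begin{enumerate}[1.]
\item If $P$ lies on a curve $(x-\alpha)(y-\beta)=\gamma$, then every set of upper Banach density at least $\delta$ contains a copy of $P$ of a scale depending only on $P$ and $\delta$.
\item For every other $P$, even the coloring statement is false.
\end{enumerate}
It follows that a finite set of rational points in the Minkowski plane is Ramsey if and only if it lies on a circle of that geometry.
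\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Ramsey problems in which the area of a configuration is fixed in advance. By the theorem of Furstenberg and Katznelson \cite{fk}, a dense subset of $\Z^2$ contains a dilate of any finite set, but the dilation factor cannot be prescribed. Graham \cite{graham} found that, for right triangles in finite colorings, the area can be prescribed if the two axes may be stretched separately. We characterize the configurations for which this is possible, both for colorings and for sets of positive density.

\subsection{Configurations of prescribed scale}

Let $P\subseteq\Z^2$ be finite. A \emph{copy of $P$ of scale $N$} is a set
\[
z+\{(sa,tb):(a,b)\in P\},\qquad z\in\Z^2,\quad s,t\in\N,\quad st=N.
\]
Passing from $P$ to such a copy multiplies all areas by $N$.

For $P=\{(0,0),(1,0),(0,1)\}$, Graham showed that for every $r$ there is an $N$ such that every $r$-coloring of $\Z^2$ contains a monochromatic copy of scale $N$ \cite[Theorem 1]{graham}. He asked whether his result can be generalized to configurations that are not simplices (\cite[p.~96]{graham}; see \cite[Section 1.2]{kovac} for the history). Kova\v{c} \cite{kovac} showed that it fails for rectangles, even if rotations are allowed. Davies \cite{davies} deduced from Graham's theorem that the Minkowski plane has infinite chromatic number, and he raised the corresponding density problem. Goswami and Liu \cite{gl} proved a density theorem for two-point configurations, answering a question of Fish \cite{fish}. Density theorems for right triangles in measurable subsets of Euclidean space appear in \cite{kovac,bk}.

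We answer Graham's question completely in the setting of his lattice theorem. Below, $d^*$ denotes upper Banach density.

\begin{main}\label{thm:A}
For a finite set $P\subseteq\Z^2$, the following are equivalent:
\begin{enumerate}[(i)]
\item There are $\alpha,\beta,\gamma\in\Q$ such that $(a-\alpha)(b-\beta)=\gamma$ for all $(a,b)\in P$.
\item For every $r\in\N$ there is an $N\in\N$ such that every $r$-coloring of $\Z^2$ contains a monochromatic copy of $P$ of scale $N$.
\item For every $\delta>0$ there is an $N\in\N$ such that every $E\subseteq\Z^2$ with $d^*(E)\ge\delta$ contains a copy of $P$ of scale $nN$ for every $n\in\N$.
\item For every $\delta>0$ there are $N\in\N$ and $c>0$ with the following property. If $T$ is a measure-preserving action of $\Z^2$ on a probability space $(X,\mu)$, $\mu(A)\ge\delta$, and $n\in\N$, then there are $s,t\in\N$ with $st=nN$ and
\[
\mu\Big(\bigcap_{(a,b)\in P}T_{(sa,tb)}^{-1}A\Big)\ge c.
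\]
\end{enumerate}
\end{main}

Condition (i) holds for every non-collinear triple, whatever the directions of its sides. It holds for the convex polygons $\{(d,n/d):d\in\N,\ d\mid n\}$, which can have arbitrarily many vertices. With $\gamma=0$, it holds for the crosses $\{(j,0),(0,j):|j|\le k\}$. Thus a dense set contains a horizontal and a vertical progression of any given odd length, with a common center and with a prescribed product of common differences. The condition fails for three points on an oblique line and for the vertices of an axis-parallel rectangle. Our proof gives no bound on $N$.

Theorem \ref{thm:A} has a geometric reformulation. Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer, and Straus \cite{egmrss} showed that Euclidean Ramsey sets must lie on spheres. For rational configurations in the Minkowski plane, the analogous condition is also sufficient, and no extra dimensions are needed.

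\begin{corollary}\label{cor:mink}
Equip $\R^2$ with the form $x^2-y^2$, and let $F\subseteq\Q^2$ be finite. Every finite coloring of $\R^2$ contains a monochromatic image of $F$ under an affine isometry if and only if $F$ lies on a curve $(x-x_0)^2-(y-y_0)^2=c$.
\end{corollary}

\subsection{Invariance under dilation}

For $t\in\Q_{>0}$ and $(a,b)\in\Q^2$, write $t\cdot(a,b)=(ta,b/t)$. A \emph{Lorentz system} is a standard probability space $(X,\mu)$ with measure-preserving actions $(T_v)_{v\in\Q^2}$ and $(M_t)_{t\in\Q_{>0}}$ such that $M_tT_v=T_{t\cdot v}M_t$. Let $\I$ be the $\sigma$-algebra of sets invariant under every $M_t$. For a finite set $P\subseteq\Q^2$ and functions $f_v\in L^\infty(\I)$, put
\begin{equation}\label{eq:Lambda}
\Lambda(u):=\int_X\prod_{(a,b)\in P}f_{(a,b)}\circ T_{(ua,b)}\,d\mu,\qquad u\in\Q_{>0}.
\end{equation}
All symmetries of a Lorentz system preserve area, so they do not relate different values of $u$. The main work in this paper is to prove the following:

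\begin{main}\label{thm:B}
If $P\subseteq\Q^2$ is finite and satisfies condition (i) of Theorem \ref{thm:A}, then $\Lambda(u)$ does not depend on $u$.
\end{main}

\subsection{Method}

Parts of our argument resemble the plan by which Ackelsberg \cite[Section 6]{ack}, extending work of Griesmer \cite{griesmer}, constructs sets of recurrence in countable abelian groups. There, a Kronecker set supplies many coordinates that can be prescribed independently, and a concentration inequality is applied in those coordinates. The dynamics is described by measures on the dual group, and Forrest's uniformity of recurrence \cite{forrest} produces finite sets.

Our group is $\Q^2$, and the independent coordinates come from reciprocals of primes. As $\ell$ runs over the primes up to $m$, the points $(1/\ell,\ell)$ have first coordinates that are independent modulo $\Z$, while their second coordinates stay among $m$ consecutive integers. We turn this imbalance, by means of a concentration inequality, into control of \eqref{eq:Lambda} by Host--Kra factors. Weak mixing alone gives no cancellation along reciprocals: by the first main theorem of \cite{ack}, $(1/n)$ is a rigidity sequence for a weakly mixing action of $\Q$. We then classify invariant measures on nilpotent versions of the dual group of $\Q$, and return to $\Z^2$ by a uniformity argument.

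Several ideas are borrowed. Averaging over dilations to gain exact invariance comes from the theory of strongly stationary processes \cite{jenvey,fra}, and affine actions of fields were used in Ramsey theory by Bergelson and Moreira \cite{bm}. Section \ref{sec:char} is an entropy argument in the spirit of \cite{dl,fh}. Its random sampling step resembles the lower bound of Katz and Trevisan for locally decodable codes \cite{kt}. For abelian groups, Theorem \ref{thm:class} is closely related to the measure rigidity results of Einsiedler and Lindenstrauss \cite{el}, which we do not use.

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:char} finds characteristic factors for \eqref{eq:Lambda}, and Section \ref{sec:class} classifies invariant measures on nilsolenoids. These two sections are independent of each other. They are combined in Section \ref{sec:B} to prove Theorem \ref{thm:B}. Theorem \ref{thm:A} and its corollary are deduced in Section \ref{sec:A}.

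\section{Preliminaries}\label{sec:prelim}

Functions are real-valued, apart from exponentials and Fourier transforms. We write $\avg$ for an average over a finite set, $T_vf=f\circ T_v$, and $T_{a,b}=T_{(a,b)}$. In $\Q^d$ we use the F{\o}lner sequence $\Phi_n:=\frac1{n!}\{1,\dots,n\cdot n!\}^d$.

In a Lorentz system,
\begin{equation}\label{eq:inv}
(T_vf)\circ M_t^{-1}=T_{t\cdot v}f\qquad\text{for }f\in L^\infty(\I).
\end{equation}
Exchanging the two coordinates and replacing $M_t$ by $M_{1/t}$ gives another Lorentz system. This is what we mean when we argue by symmetry.

\subsection{Host--Kra factors}

Let $\Gamma$ be one of the groups $\Gamma_1:=\Q\times\{0\}$, $\Gamma_2:=\{0\}\times\Q$, or $\Q^2$. For $s\ge1$ and bounded functions $f_\iota$, the averages over $h\in\Gamma^s$ of
\[
\prod_{\iota\in\{0,1\}^s\setminus\{0\}}T_{\iota_1h_1+\dots+\iota_sh_s}f_\iota
\]
converge in $L^2(\mu)$ along every F{\o}lner sequence, always to the same limit \cite{zk}. These limits are the \emph{dual functions} of order $s$. We use three known facts (see \cite{hk} for $\Z$ and \cite{tz} for countable abelian groups).
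\begin{enumerate}[(Z1)]
\item The closed linear span of the dual functions of order $s$ is $L^2(\ZZ_s(\Gamma))$ for a $\sigma$-algebra $\ZZ_s(\Gamma)$, which increases with $s$. A bounded $f$ is orthogonal to it if and only if the Host--Kra seminorm $\|f\|_{U^s(\Gamma)}$ vanishes.
\item If $\|g\|_{U^s(\Gamma_1)}=0$ and $x_1,\dots,x_s\in\Q$ are distinct, then $\avg_{t\in\Phi_n}\int\prod_iT_{tx_i,0}g\,d\mu\to0$. This is the usual van der Corput estimate for linear patterns.
\item The concatenation theorem of Tao and Ziegler \cite{tz} gives $\ZZ_s(\Gamma_1)\cap\ZZ_s(\Gamma_2)\subseteq\ZZ_{2s-1}(\Q^2)$.
\end{enumerate}
Put $\ZZ(\Gamma):=\bigvee_s\ZZ_s(\Gamma)$.

\begin{lemma}\label{lem:HK}
The following hold in every Lorentz system.
\begin{enumerate}[(1)]
\item If $f\in L^\infty(\I)$, then $E(f\mid\ZZ(\Gamma))\in L^\infty(\I)$.
\item $\ZZ(\Gamma_1)\cap\ZZ(\Gamma_2)\subseteq\ZZ(\Q^2)$.
\item If $g\in L^\infty(\I)$ and $E(g\mid\ZZ(\Gamma_1))=0$, then $\int\prod_{x\in F}T_{x,0}g\,d\mu=0$ for every nonempty finite $F\subseteq\Q$.
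\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each $M_t$ normalizes the action of $\Gamma$. It therefore permutes the dual functions and commutes with $E(\cdot\mid\ZZ(\Gamma))$.

(2) If $\mathcal Y$ is a $\Gamma_1$-invariant $\sigma$-algebra, then $E(\cdot\mid\ZZ_s(\Gamma_1))$ preserves $L^\infty(\mathcal Y)$, as one sees by applying (Z1) inside the factor $\mathcal Y$. Hence $E(E(f\mid\ZZ_s(\Gamma_2))\mid\ZZ_s(\Gamma_1))$ is $\ZZ(\Q^2)$-measurable by (Z3). If $f$ is measurable for both $\ZZ(\Gamma_1)$ and $\ZZ(\Gamma_2)$, these functions converge to $f$.

(3) By \eqref{eq:inv}, the integral is unchanged when $F$ is replaced by $tF$ with $t>0$. Average over $t$ and apply (Z2).
\end{proof}

\subsection{Nilsolenoids}

Let $\A=\R\times\A_f$ be the adeles of $\Q$. The solenoid $\Sol:=\A/\Q$ is a vector space over $\Q$. It is the dual group of $\Q$ under the pairing $(r,\zeta)\mapsto e(r\zeta)$, where $e$ is the character of $\Sol$ that equals $e^{2\pi ix}$ on $\R$. Weyl differencing gives
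\begin{equation}\label{eq:weyl}
\avg_{t\in\Phi_n}e(t^w\zeta)\to0\qquad(w\in\N,\ \zeta\in\Sol\setminus\{0\}).
\end{equation}
As in Wiener's lemma, it follows that for a finite signed measure $\sigma$ on $\Sol$ and $r\in\Q\setminus\{0\}$,
\begin{equation}\label{eq:wiener}
\av g_{t\in\Phi_n}|\widehat\sigma(t^wr)|^2\to\sum_{\zeta\in\Sol}\sigma(\{\zeta\})^2.
\end{equation}

A \emph{rational nilpotent group} $H$ is given by a finite-dimensional nilpotent Lie algebra $\h$ over $\Q$. For a $\Q$-algebra $R$, the group $H(R)$ is $\h\otimes R$ with the Baker--Campbell--Hausdorff product. Subgroups and homomorphisms of such groups are always those coming from Lie algebras over $\Q$. The \emph{nilsolenoid} of $H$ is the compact space $X_H:=H(\A)/H(\Q)$.

Since $H(\Q)$ is dense in $H(\A_f)$, the quotient of $X_H$ by a compact open subgroup $K\le H(\A_f)$ is the nilmanifold $H(\R)/(K\cap H(\Q))$, and $X_H$ is the inverse limit of these quotients. Consequently, $H(\R)$ acts minimally on $X_H$, and the Haar measure $m_H$ is its only invariant probability measure. By Mal'cev's theorem, every nilmanifold of a connected, simply connected nilpotent Lie group is a factor of some $X_H$. A homomorphism $\pi$ sends $m_H$ to $m_{\pi(H)}$.

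If $H\le L$ and $g=(g_\infty,g_f)\in L(\A)$, we call the measure $g\,m_H$ on $X_L$ \emph{homogeneous}. Its stabilizer in $L(\R)$ is $g_\infty H(\R)g_\infty^{-1}$, because $L(\R)\cap H(\A)L(\Q)=H(\R)$. The stabilizer acts minimally and uniquely ergodically on the support.

A \emph{character} of $H$ is a linear functional $\xi$ on $\h/[\h,\h]$. It induces a map $\xi:X_H\to\Sol$.

\begin{lemma}\label{lem:leibman}
Let $\varphi:\Z^2\to H(\A)$ be a polynomial with coefficients in $\h\otimes\A$. Suppose that, for every character $\xi\ne0$, some nonconstant monomial of $\xi\circ\varphi$ has a coefficient $c$ for which $e(c)$ is not a root of unity. Then the points $\varphi(n)H(\Q)$, $n\in\{1,\dots,N\}^2$, equidistribute with respect to $m_H$ as $N\to\infty$.
\end{lemma}

\begin{proof}
It suffices to work modulo a compact open subgroup $K\le H(\A_f)$. The finite part of $\varphi$ extends continuously to $\widehat\Z^2$. So there is a $q$ such that, on each coset of $q\Z^2$, it takes values in a single coset $K\delta$ with $\delta\in H(\Q)$. On that coset, the image of $\varphi(n)$ in $H(\R)/(K\cap H(\Q))$ is the polynomial sequence $\varphi_\infty(n)\delta^{-1}$. By the hypothesis and Weyl's theorem, its projection to the horizontal torus is equidistributed. Leibman's theorem \cite{leibman} states that this implies equidistribution in the nilmanifold.
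\end{proof}

\section{Characteristic factors}\label{sec:char}

Fix a Lorentz system. In this section, $\EE$ denotes expectation over auxiliary random choices.

\subsection{A sampling inequality}

A function orthogonal to $\ZZ(\Gamma_1)$ cannot be predicted from a sparse sample of a row:

\begin{lemma}\label{lem:sample}
Let $g\in L^\infty(\I)$ satisfy $|g|\le1$ and $E(g\mid\ZZ(\Gamma_1))=0$. Let $\Sigma$ be a random subset of $\Q$ with translation-invariant law, containing $0$ with probability $\rho$. Let $W\subseteq\Q$ be finite, and let $\kappa$ be a measurable function on $X$ with at most $Q$ values. Suppose that $\tilde f:X\to[-1,1]$ is a random function which, for each outcome, is a function of $(T_{x,0}\kappa)_{x\in W\cap\Sigma}$. Then
\[
\Big|\EE\int g\tilde f\,d\mu\Big|\le\sqrt{2\rho\log Q}.
\]
\end{lemma}

\begin{proof}
By conditioning on $W\cap\Sigma$, we may assume that $\tilde f=f_{W\cap\Sigma}$, where each $f_S$ is a fixed function of $(T_{x,0}\kappa)_{x\in S}$.

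Let $\Phi\subseteq\Q$ be finite and $\theta>0$. For $|y|\le1$ we have $e^{\theta y}\le\cosh\theta+y\sinh\theta$. Multiplying such inequalities and using Lemma \ref{lem:HK}(3) gives the Azuma--Hoeffding bound
\[
\int\exp\Big(\theta\sum_{x\in\Phi}w_xT_{x,0}g\Big)d\mu\le(\cosh\theta)^{|\Phi|}\le e^{\theta^2|\Phi|/2}
\]
for every $w\in[-1,1]^\Phi$. By Jensen's inequality and the optimal choice of $\theta$, every finite set $\mathcal V\subseteq[-1,1]^\Phi$ satisfies
\[
\int\max_{w\in\mathcal V}\sum_{x\in\Phi}w_xT_{x,0}g\,d\mu\le\sqrt{2|\Phi|\log|\mathcal V|}.
\]
For fixed $\Sigma$, the vector $(T_{x,0}f_{W\cap(\Sigma-x)})_{x\in\Phi}$ takes at most $Q^{|\Sigma\cap(\Phi+W)|}$ values on $X$. Since $\Sigma-x$ has the same law as $\Sigma$, we get
\[
|\Phi|\,\EE\int g\tilde f\,d\mu\le\EE\sqrt{2|\Phi|\,|\Sigma\cap(\Phi+W)|\log Q}\le\sqrt{2\rho|\Phi|\,|\Phi+W|\log Q}.
\]
Let $\Phi$ run through a F{\o}lner sequence. The same argument applies to $-g$.
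\end{proof}

\subsection{Configurations with distinct coordinates}

\begin{proposition}\label{prop:generic}
Suppose that no two points of the finite set $P\subseteq\Q^2$ lie on a horizontal or vertical line. Then for $f_v\in L^\infty(\I)$,
\[
\int\prod_{v\in P}T_vf_v\,d\mu=\int\prod_{v\in P}T_vE(f_v\mid\ZZ(\Q^2))\,d\mu.
\]
\end{proposition}

The plan is to reconstruct the relevant part of $f_v$ along a row from a strip of height $O(m)$, using only a small proportion of its columns. One block of primes lowers this proportion by a factor $m^{-1/k}$, where $k=|P|$. Different blocks do not interfere with each other, so $k+1$ of them more than make up for the height of the strip.

\begin{proof}
We may assume $k=|P|\ge2$. Put $\D_0:=\I$. For $j\ge1$, let $\D_j$ be the $\sigma$-algebra generated by the functions
\begin{equation}\label{eq:gen}
E\Big(\prod_{w\in(P-v)\setminus\{0\}}T_wf_w\ \Big|\ \I\Big),\qquad v\in P,\quad f_w\in L^\infty(\D_{j-1}).
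\end{equation}
By induction, $\D_j\subseteq\D_{j-1}$. If every $f_v$ is $\D_{j-1}$-measurable, then we can replace the $f_v$ one at a time by $E(f_v\mid\D_j)$ without changing $\int\prod_vT_vf_v\,d\mu$. Thus, for $f_v\in L^\infty(\I)$, this integral depends only on the functions $E(f_v\mid\D_{k+1})$. By Lemma \ref{lem:HK}(1), it suffices to prove $\D_{k+1}\subseteq\ZZ(\Q^2)$. By Lemma \ref{lem:HK}(2) and symmetry, it suffices to prove $\D_{k+1}\subseteq\ZZ(\Gamma_1)$.

Let $m$ be a large integer and $p:=m^{-1/k}$. For $1\le i\le k+1$, let $B_i$ be the set of primes in $(2^{i-1}m,2^im]$. Let $\Delta_i$ be the additive group of rationals whose denominators have no prime factor in $B_i$. Form a random set $\Sigma_i\subseteq\Q$ by including each coset of $\Delta_i$ with probability $p$, all choices being independent.

For $0\le j\le k+1$, call $f\in L^\infty(\mu)$ \emph{$j$-decodable} if, for every $\ep>0$, there are a finite-valued measurable function $\kappa$ and an integer $q\ge1$ with the following property. For all large $m$, there are a finite set $W\subseteq\Q$ and a random function $\tilde f$ such that:
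\begin{itemize}
\item $W\subseteq\Delta_i$ for all $i>j$;
\item $\tilde f$ depends on finitely many of the choices defining $\Sigma_1,\dots,\Sigma_j$;
\item $\|\tilde f\|_\infty\le\|f\|_\infty$ and $\EE\|f-\tilde f\|_1<\ep$;
\item for each outcome, $\tilde f$ is a function of the variables
\[
T_{x,y}\kappa,\qquad x\in W\cap\Sigma_1\cap\dots\cap\Sigma_j,\quad y\in q^{-1}\Z\cap[-qm,qm].
\]
\end{itemize}

\begin{claim}
Every function in $L^\infty(\D_j)$ is $j$-decodable.
\end{claim}

\begin{proof}[Proof of Claim]
For $j=0$, approximate by a simple function and take $W=\{0\}$. Let $j\ge1$. The $j$-decodable functions form an algebra closed under bounded $L^1$ limits: one combines the functions $\kappa$ into a tuple, multiplies the integers $q$, takes the union of the sets $W$, and truncates. So it suffices to decode a function $D$ of the form \eqref{eq:gen} with $|f_w|\le1$. Write $w=(a_w,b_w)$. The $k-1$ numbers $a_w$ are distinct and nonzero.

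By the mean ergodic theorem and \eqref{eq:inv}, there is a finite set $R\subseteq\Q_{>0}$ such that
\[
\Big\|D-\avg_{t\in R}\prod_wT_{t\cdot w}f_w\Big\|_1<\ep.
\]
The set $R$ does not depend on $m$. Since $D$ is $\I$-measurable, the inequality remains true with $t/\ell$ in place of $t$, for any $\ell\in B_j$.

Let $\theta_{t,\ell}$ equal $p^{-(k-1)}$ if $ta_w/\ell\in\Sigma_j$ for every $w$, and $0$ otherwise. For large $m$ and fixed $t\in R$, the cosets $ta_w/\ell+\Delta_j$ are distinct for distinct pairs $(w,\ell)$. The variables $(\theta_{t,\ell})_{\ell\in B_j}$ are therefore independent, with mean $1$ and variance at most $m^{1-1/k}=o(|B_j|)$. Hence, for large $m$,
\[
\EE\Big\|D-\avg_{t\in R,\ \ell\in B_j}\theta_{t,\ell}\prod_wT_{ta_w/\ell,\ \ell b_w/t}f_w\Big\|_1<2\ep.
\]
By induction, each $f_w$ has an approximation $\tilde f_w$ as in the definition of $(j-1)$-decodability, and we may use the same $\kappa,q,W$ for all $w$. These approximations are independent of $\Sigma_j$. Replacing every $f_w$ by $\tilde f_w$ thus increases the expected error by at most $(k-1)\ep$. Let $\tilde D$ be the resulting average, truncated at $\pm\|D\|_\infty$.

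Every variable used by $\tilde D$ has the form $T_{x+ta_w/\ell,\ y+\ell b_w/t}\kappa$, where $ta_w/\ell\in\Sigma_j$ and $T_{x,y}\kappa$ is used by $\tilde f_w$. Since $x\in\Delta_j$, the new first coordinate lies in $\Sigma_j$. For large $m$, we have $ta_w/\ell\in\Delta_i$ whenever $i\ne j$. So the new first coordinate still lies in $\Sigma_i$ for $i<j$ and in $\Delta_i$ for $i>j$. The new second coordinate is $O(m)$, and its denominator divides an integer independent of $m$. Thus $D$ is $j$-decodable.
\end{proof}

Now let $f\in L^\infty(\D_{k+1})$ with $|f|\le\frac12$, and put $g:=f-E(f\mid\ZZ(\Gamma_1))$. Apply Lemma \ref{lem:sample} to the approximation $\tilde f$ given by the claim. Here $\Sigma=\bigcap_i\Sigma_i$, and the finite-valued function is the tuple of the $2q^2m+1$ vertical translates of $\kappa$. We obtain
\[
\|g\|_2^2=\int gf\,d\mu\le\ep+O\big((p^{k+1}m)^{1/2}\big)=\ep+O\big(m^{-1/(2k)}\big),
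\]
with an implied constant independent of $m$. Letting $m\to\infty$ and then $\ep\to0$ gives $g=0$.
\end{proof}

\subsection{Crosses}

\begin{proposition}\label{prop:cross}
Let $A\subseteq\Q\setminus\{0\}$ and $B\subseteq\Q$ be finite, and let $f_a,g_b\in L^\infty(\I)$. Then
\[
\int\prod_{a\in A}T_{a,0}f_a\prod_{b\in B}T_{0,b}g_b\,d\mu
\]
is unchanged when any $f_a$ is replaced by $E(f_a\mid\ZZ(\Gamma_1))$.
\end{proposition}

\begin{proof}
Assume that all functions are bounded by $1$, that $E(f_{a_0}\mid\ZZ(\Gamma_1))=0$, and that the integral is nonzero. We seek a contradiction. Put $F_n:=\prod_aT_{a/n,0}f_a$. By \eqref{eq:inv},
\begin{equation}\label{eq:vdc}
\limsup_{N\to\infty}\ \avg_{n\le N}\Big|\int F_n\prod_{b\in B}T_{0,bn}g_b\,d\mu\Big|>0.
\end{equation}

We first remove the vertical arm. Suppose \eqref{eq:vdc} holds for some uniformly bounded functions $F_n$ and $g_b$, and let $b_0\in B$. The integral equals $\langle g_{b_0},u_n\rangle$, where
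\[
u_n:=T_{0,-b_0n}\Big(F_n\prod_{b\ne b_0}T_{0,bn}g_b\Big).
\]
Van der Corput's lemma, applied to $\pm u_n$ with suitable signs, gives an $h\ge1$ for which $|\langle u_n,u_{n+h}\rangle|$ has positive upper mean. This says that \eqref{eq:vdc} holds for the set $B\setminus\{b_0\}$ and the functions $F_n\cdot T_{0,-b_0h}F_{n+h}$ and $g_b\cdot T_{0,(b-b_0)h}g_b$.

After $|B|$ steps, we have finitely many $y_j\in\Q$ and $c_j\in\N$ such that $\int F_n\prod_jT_{0,y_j}F_{n+c_j}\,d\mu$ does not tend to $0$. Translating by $(-a_0/n,0)$ puts this integral in the form
\begin{equation}\label{eq:row}
\int f_{a_0}\prod_{i=1}^dT_{r_i(n),0}G_i\,d\mu.
\end{equation}
The functions $G_i$ are bounded by $1$ and do not depend on $n$. Each $r_i(n)$ is either $(a-a_0)/n$ with $a\ne a_0$, or $a/(n+c_j)-a_0/n$. It has a pole at $0$, so it takes each value finitely often.

After a uniform approximation and a change of sign, we may assume that the tuple $\kappa=(G_i)$ has a finite number $Q$ of values and that \eqref{eq:row} is at least $\eta>0$ for infinitely many $n$. Choose such integers $n_1,\dots,n_J$ for which the sets $W_l:=\{r_i(n_l):i\le d\}$ are pairwise disjoint. Let $\Sigma$ contain each rational independently with probability $p$. At each point of $X$, the random variable
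\[
\avg_{l\le J}\ p^{-|W_l|}\,\mathbf 1_{W_l\subseteq\Sigma}\prod_iT_{r_i(n_l),0}G_i
\]
has mean $\avg_l\prod_iT_{r_i(n_l),0}G_i$ and variance at most $(p^dJ)^{-1}$. Applying Lemma \ref{lem:sample} to its truncation at $\pm1$ yields
\[
\eta\le\sqrt{2p\log Q}+(p^dJ)^{-1/2}.
\]
This is false if we take $p$ small and then $J$ large.
\end{proof}

\section{Invariant measures on nilsolenoids}\label{sec:class}

Let $H$ be a rational nilpotent group with a Lie algebra grading $\h=\bigoplus_{w\in\Z}\h_w$. We call $w$ the \emph{weight}, and write $H_0$ for the subgroup with Lie algebra $\h_0$. An action of $\Q^2\rtimes\Q_{>0}$ on $X_H$ is \emph{affine} if:
\begin{itemize}
\item $M_t$ is induced by the automorphism that multiplies $\h_w$ by $t^w$;
\item each $T_v$ is induced by a map $x\mapsto h_v\alpha_v(x)$, where $h_v\in H(\A)$ and $\alpha_v$ is a unipotent automorphism of $H$.
\end{itemize}

\begin{theorem}\label{thm:class}
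Every ergodic invariant probability measure for an affine action has the form $g\,m_{H'}$, where $H'$ is a graded subgroup of $H$ and $g\in H_0(\A)$.
\end{theorem}

We begin with two observations. First, $T_v$ conjugates left translation by $k\in H(\R)$ to left translation by $h_{v,\infty}\alpha_v(k)h_{v,\infty}^{-1}$. This defines a representation of $\Q^2\rtimes\Q_{>0}$ on $\h\otimes\R$. On the center, on the abelianization, and on the set of ideals, $v$ acts as $\alpha_v$ does. Second, each orbit $n\mapsto T_v^nx$ lifts to a polynomial map $\Z\to H(\A)$. To see this, take powers of $(h_v,\alpha_v)$ in the nilpotent group with Lie algebra $\h\rtimes\Q\log\alpha_v$.

Call an ergodic invariant probability measure $\lambda$ \emph{nondegenerate} if no nonzero character $\xi:X_H\to\Sol$ is $\lambda$-a.e.\ constant. This property passes to invariant quotients of $H$. We will show that it forces $\lambda=m_H$.

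\subsection{Nonnegative weights}

\begin{lemma}\label{lem:pos}
If $\h$ has no negative weights and $\lambda$ is nondegenerate, then $\lambda=m_H$.
\end{lemma}

\begin{proof}
Say that a character has weight $w$ if $\xi\circ M_t=t^w\xi$. Let $\xi\ne0$ have weight $w>0$. The set $\{\xi=0\}$ is invariant under $M_t$. For a.e.\ $x$ in this set, the polynomial $n\mapsto\xi(T_v^nx)$ has infinitely many zeros by Poincar\'e recurrence, so it vanishes identically. Thus the set is also invariant under $T_v$, modulo null sets. It is null by ergodicity and nondegeneracy. The law of $\xi$ is invariant under multiplication by $t^w$ and has no atom at $0$. By \eqref{eq:weyl}, it is Haar measure on $\Sol$.

We claim that for $\lambda$-a.e.\ $x$, the polynomial orbit $(n,l)\mapsto M_nT_{0,1}^lx$ satisfies the hypothesis of Lemma \ref{lem:leibman}. Let $\xi\ne0$ be any character. If it has a nonzero component $\xi_w$ of weight $w>0$, then the coefficient of $n^wl^0$ in $\xi(M_nT_{0,1}^lx)$ is $\xi_w(x)$, which is Haar distributed.

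Otherwise, $\xi$ has weight $0$. On the abelianization, write $\alpha_{(a,b)}=\exp(aD_1+bD_2)$. The relation $M_tT_v=T_{t\cdot v}M_t$ shows that $D_1$ raises weights by $1$ and $D_2$ lowers them by $1$. Hence $\xi D_1=0$, and $\xi D_2$ has weight $1$.

Suppose $\xi D_2=0$. Then $\xi\circ T_v-\xi$ is a constant $\chi(v)$, which is additive in $v$ and satisfies $\chi(t\cdot v)=\chi(v)$. Taking $t=2$ and $v$ on an axis gives $\chi=0$. So $\xi$ is an invariant function, contrary to ergodicity and nondegeneracy. Therefore $\xi D_2\ne0$. The coefficient of $l$ in $\xi(M_nT_{0,1}^lx)$ is $(\xi D_2)(x)$ plus a constant, and it is Haar distributed.

Since there are only countably many characters, the claim follows. Thus the orbit of $\lambda$-a.e.\ $x$ equidistributes with respect to $m_H$. Integrating against the invariant measure $\lambda$ gives $\lambda=m_H$.
\end{proof}

\subsection{Weights of both signs}

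We need the nilpotent case of the Mautner phenomenon \cite{moore}, and include its short proof.

\begin{lemma}\label{lem:mautner}
In a continuous unitary representation of $H(\R)$, the Lie algebra $\mathfrak s$ of the stabilizer of a vector $F$ is an ideal.
\end{lemma}

\begin{proof}
Suppose that the normalizer $\mathfrak m$ of $\mathfrak s$ is proper. By nilpotency, some $U\notin\mathfrak m$ normalizes $\mathfrak m$. Choose $Y\in\mathfrak s$ with $[U,Y]\notin\mathfrak s$, and let $\tau\in\R$. The element
\[
k_\ep:=\exp(\ep U)\exp(\tau Y/\ep)\exp(-\ep U)
\]
satisfies $k_\ep F\to F$ as $\ep\to0$. It lies in $\exp\mathfrak m$, and its image modulo $\exp\mathfrak s$ tends to that of $\exp(\tau[U,Y])$. So $\exp(\tau[U,Y])F=F$ for every $\tau$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:mixed}
If $\lambda$ is nondegenerate, then $\lambda=m_H$.
\end{lemma}

\begin{proof}
We use induction on $\dim\h$, the case $\h=0$ being trivial. The central vectors fixed by every $\alpha_v$ form a nonzero graded subspace. Choose a line in it of some weight $w$, and let $Z$ be the corresponding subgroup. By symmetry, assume $w\ge0$. The group $Z(\A)/Z(\Q)\simeq\Sol$ acts freely on $X_H$ with quotient $X_{H/Z}$. By induction, $\lambda$ projects to $m_{H/Z}$.

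For $m_H$-a.e.\ $x$, write the conditional measure of $\lambda$ on the fiber through $x$ as $\int\delta_{\zeta x}\,d\sigma_x(\zeta)$, where $\sigma_x$ is a probability measure on $\Sol$. Put $F_r(x):=\widehat\sigma_x(r)$ for $r\in\Q$. An element $k\in H(\R)$ preserves $\lambda$ if and only if $\sigma_{kx}=\sigma_x$ a.e., that is, if and only if it fixes every $F_r\in L^2(m_H)$. By Lemma \ref{lem:mautner}, the Lie algebra $\mathfrak s$ of the stabilizer of $\lambda$ is an ideal.

\begin{claim}
$\h_j\subseteq\mathfrak s$ for every $j<0$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $k\in\exp(\h_j\otimes\R)$, so that $M_t(k)\to1$ as $t\to\infty$. Invariance of $\lambda$ shows that $\sigma_{M_tx}$ is the image of $\sigma_x$ under multiplication by $t^w$. Hence $F_r\circ M_t=F_{t^wr}$, and
\begin{equation}\label{eq:small}
\|F_{t^wr}\circ k-F_{t^wr}\|_2=\|F_r\circ M_t(k)-F_r\|_2\xrightarrow[t\to\infty]{}0.
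\end{equation}
If $w=0$, we are done.

Let $w>0$. Average the square of \eqref{eq:small} over $t\in\Phi_n$. By \eqref{eq:wiener}, the measures $\sigma_{kx}$ and $\sigma_x$ have the same atomic part for a.e.\ $x$. Now let $\sigma_x^c$ be the continuous part of $\sigma_x$. The integral $\int|\widehat{\sigma_x^c}(r)|^2\,dm_H(x)$ is unchanged when $r$ is replaced by $t^wr$, so it vanishes for $r\ne0$ by \eqref{eq:wiener}. Thus $\sigma_x^c$ is a multiple of Haar measure, and it is determined by the mass of the atomic part. It follows that $\sigma_{kx}=\sigma_x$ a.e.
\end{proof}

Let $N$ be the subgroup whose Lie algebra is the ideal generated by the spaces $\alpha_v(\h_j)$ with $v\in\Q^2$ and $j<0$. It is graded and invariant under every $\alpha_v$. Since $\lambda$ is invariant, the ideal $\mathfrak s$ is also invariant under every $\alpha_v$. By the claim, $N(\R)$ preserves $\lambda$. This group acts uniquely ergodically on each fiber of $X_H\to X_{H/N}$, so $\lambda$ has the same conditional measures on these fibers as $m_H$. Finally, $H/N$ has no negative weights, so $\lambda$ projects to $m_{H/N}$ by Lemma \ref{lem:pos}. Hence $\lambda=m_H$.
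\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
We again use induction on $\dim\h$. By Lemma \ref{lem:mixed}, we may assume that the space of $\lambda$-a.e.\ constant characters is nonzero. This space is graded and invariant under every $\alpha_v$. Let $H'$ be its common kernel.

The measure $\lambda$ projects to a point mass on $X_{H/H'}$. That point is fixed by $M_2$, so its components of nonzero weight vanish. Hence $\lambda$ is carried by an invariant fiber $gX_{H'}$ with $g\in H_0(\A)$.

Identify this fiber with $X_{H'}$ by left translation. The identification commutes with $M_t$. It turns $T_v$ into the map $x\mapsto g^{-1}h_v\alpha_v(g)\alpha_v(x)$. Since this map preserves $X_{H'}$, we can write $g^{-1}h_v\alpha_v(g)=h'\delta$ with $h'\in H'(\A)$ and $\delta\in H(\Q)$. On $X_{H'}$, the map is then
\[
x\mapsto h'\,\delta\alpha_v(x)\delta^{-1}.
\]
The automorphism $\Ad(\delta)\alpha_v$ preserves $H'$. It is unipotent because it is unipotent on the abelianization of $H$. So the action on $X_{H'}$ is affine, and the induction hypothesis applies.
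\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

\subsection{Polynomial models}

Let $G$ be a rational nilpotent group. Write $\mathfrak g^{(0)}=\mathfrak g^{(1)}=\mathfrak g$ and $\mathfrak g^{(n+1)}=[\mathfrak g,\mathfrak g^{(n)}]$ for $n\ge1$. The polynomials
\[
\omega(x,y)=\sum_{i,j\ge0}c_{ij}x^iy^j,\qquad c_{ij}\in\mathfrak g^{(i+j)},
\]
form a nilpotent Lie algebra under the pointwise bracket. Let $L(G,\Q^2)$ be its group. The polynomials in $x$ alone and in $y$ alone give subgroups $L(G,\Gamma_1)$ and $L(G,\Gamma_2)$.

On $L=L(G,\Gamma)$, the formulas
\[
(T_v\omega)(z)=\omega(z+v),\qquad(M_t\omega)(z)=\omega(t^{-1}\cdot z)
\]
define an action of $\Gamma\rtimes\Q_{>0}$ by automorphisms. The $T_v$ are unipotent, and $x^iy^j$ has weight $j-i$. Evaluation at $v\in\Gamma$ is a homomorphism $L\to G$, so it induces a map $\omega\mapsto\omega(v)$ from $X_L$ to $X_G$.

\begin{lemma}\label{lem:model}
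Let $f_1,\dots,f_k:X\to[-1,1]$ be measurable with respect to $\I\cap\ZZ(\Gamma)$, and let $\ep>0$. There are a group $L=L(G,\Gamma)$, continuous functions $\phi_i:X_G\to[-1,1]$, and a $(\Gamma\rtimes\Q_{>0})$-invariant measure $\lambda$ on $X\times X_L$ with first marginal $\mu$, such that
\[
\int|f_i(x)-\phi_i(\omega(0))|\,d\lambda(x,\omega)\le\ep\qquad(1\le i\le k).
\]
\end{lemma}

\begin{proof}
Identify $\Gamma$ with $\Q^d$, where $d\in\{1,2\}$. We use the inverse theorem of Green, Tao, and Ziegler \cite{gtz}. It states that a function on $\{1,\dots,N\}$, bounded by $1$ and with Gowers $U^s$ norm at least $\eta$, has correlation at least $c(s,\eta)>0$ with a nilsequence $n\mapsto F(g^ny)$. The nilmanifold comes from a finite list, and both the list and a bound on the Lipschitz norm of $F$ depend only on $s$ and $\eta$.

We need the following consequence: for $s\ge2$ and $\eta>0$, there are $G$, a continuous $F:X_G\to[-1,1]$, and $c>0$ such that, for all $n$ and all $w:\Phi_n\to[-1,1]$, the quantity
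\[
C(w):=\max_{\omega\in X_L}\ \avg_{v\in\Phi_n}w(v)F(\omega(v))
\]
is nonnegative, and is at least $c$ whenever $\|w\|_{U^s(\Phi_n)}\ge\eta$. To obtain this, take the product of the nilmanifolds in the list. Replace the Lipschitz functions by a finite symmetric net of real functions, and merge these into one continuous function using an extra circle coordinate on which $\omega$ is constant. For $d=2$, first embed $\{1,\dots,N\}^2$ in an interval by the Freiman isomorphism $(n_1,n_2)\mapsto n_1+10Nn_2$.

The next step is the duality argument of \cite{gowers}. Let $D$ be a dual function of order $s$ formed from functions $|f_\iota|\le1$. For $x\in X$ and $v\in\Phi_n$, put
\[
u_x(v):=\avg_{v_1,\dots,v_s\in\Phi_n}\ \prod_{\iota\ne0}f_\iota\big(T_{v+\sum_i\iota_i(v_i-v)}x\big).
\]
The averages defining $D$ converge along every F{\o}lner sequence. Hence $u_x(v)-D(T_vx)\to0$ in $L^2(\mu)$, uniformly in $v\in\Phi_n$.

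The Gowers--Cauchy--Schwarz inequality gives $|\avg_vw(v)u_x(v)|\le O_s(\|w\|_{U^s(\Phi_n)})$. For small enough $\eta$, it follows that
\[
\avg_{v\in\Phi_n}w(v)u_x(v)\le\ep+c^{-1}C(w)\qquad\text{whenever }|w|\le1.
\]
By the Hahn--Banach theorem, $u_x$ is within $\ep$, in normalized $\ell^1(\Phi_n)$, of the convex hull of the functions $v\mapsto c^{-1}F(\omega(v))$. By random sampling, it is within $2\ep$ of an average of $r=\lceil(c\ep)^{-2}\rceil$ of them. Such an average has the form $\phi(\omega(v))$ for a fixed continuous function $\phi$ on $X_{G^r}$.

By (Z1), each $f_i$ is an $L^1$ limit of linear combinations of dual functions. Taking products of groups, truncating, and adjusting $\ep$, we therefore find $G$ and $\phi_i$ with the following property. For all large $n$, there is a map $\omega_n:X\to X_L$ with
\[
\int\avg_{v\in\Phi_n}\big|f_i(T_vx)-\phi_i(\omega_n(x)(v))\big|\,d\mu(x)\le\ep\qquad(1\le i\le k).
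\]
The map can be made measurable by choosing its values from a countable dense set.

Measures on $X\times X_L$ with first marginal $\mu$ form a compact set when tested against bounded functions that are measurable in $x$ and continuous in $\omega$. Average the law of $(T_vx,T_v\omega_n(x))$ over $v\in\Phi_n$ and take a limit point. It is $\Gamma$-invariant and satisfies the required inequalities. Now average its images under $M_t$ along a F{\o}lner sequence in $\Q_{>0}$, and take another limit point. This preserves $\Gamma$-invariance. It also preserves the inequalities, since $f_i(x)$ and $\omega(0)$ are invariant under $M_t$.
\end{proof}

We can now prove Theorem \ref{thm:B}. Translating $P$ does not affect $\Lambda$, so we assume that $ab=\gamma$ for all $(a,b)\in P$. We also assume $|f_v|\le1$.

\subsection{The case $\gamma=0$}

We may assume that $0\in P$ and, by linearity, that $f_0\ge0$. Apply Proposition \ref{prop:cross} and its symmetric counterpart for each $u$. This reduces us to the case where $f_{(a,0)}$ is $\ZZ(\Gamma_1)$-measurable and $f_{(0,b)}$ is $\ZZ(\Gamma_2)$-measurable for all $a,b\ne0$.

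Apply Lemma \ref{lem:model} to each arm, obtaining groups $L_1=L(G_1,\Gamma_1)$ and $L_2=L(G_2,\Gamma_2)$. Form the relatively independent joining of the two measures over $X$. Weight it by $f_0$ and project it to $X_{L_1\times L_2}$. The resulting finite measure $\lambda$ is invariant under every $M_t$, and for every $u$,
\[
\Big|\Lambda(u)-\int\prod_{a\ne0}\phi_{(a,0)}(\omega_1(ua,0))\prod_{b\ne0}\phi_{(0,b)}(\omega_2(0,b))\,d\lambda\Big|\le|P|\ep.
\]
Theorem \ref{thm:class}, with $\Q^2$ acting trivially, shows that each ergodic component of $\lambda$ is $g\,m_H$ with $H$ graded and $g$ of weight $0$. The automorphism $M_{1/u}\times\mathrm{id}$ of $L_1\times L_2$ is a scalar on each space of negative weight and the identity on the other weight spaces. It therefore preserves $H$ and fixes $g$. So it preserves $\lambda$, and the integral above is independent of $u$. Letting $\ep\to0$ completes this case.

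\subsection{The case $\gamma\ne0$}

For each $u$, the points $(ua,b)$ have distinct first coordinates and distinct second coordinates. By Proposition \ref{prop:generic}, we may assume that every $f_v$ is $\ZZ(\Q^2)$-measurable. Lemma \ref{lem:model} gives an invariant measure $\lambda$ on $X_L$, where $L=L(G,\Q^2)$, such that
\[
\Big|\Lambda(u)-\int\prod_{(a,b)\in P}\phi_{(a,b)}(\omega(ua,b))\,d\lambda(\omega)\Big|\le|P|\ep
\]
for every $u$. By ergodic decomposition, Theorem \ref{thm:B} now follows from the next proposition.

\begin{proposition}
Let $\lambda$ be an ergodic invariant probability measure for $\Q^2\rtimes\Q_{>0}$ on $X_L$. Suppose that $ab=\gamma$ for all $(a,b)\in P$, and define $\pi_u:L\to G^P$ by $\pi_u(\omega)=(\omega(ua,b))_{(a,b)\in P}$. Then $\lambda_u:=(\pi_u)_*\lambda$ does not depend on $u\in\Q_{>0}$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:class}, $\lambda=g\,m_H$, where $g$ is a polynomial in $xy$. Let $\mathfrak k$ be the Lie algebra of the stabilizer of $\lambda$ in $L(\R)$. Since $\lambda$ is invariant, $\mathfrak k$ is invariant under every $M_t$ and $T_v$. Thus it is graded and closed under $\partial_x$ and $\partial_y$. The measure $\lambda_u$ is homogeneous, with stabilizer $\exp\pi_u(\mathfrak k)$.

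We first show that this stabilizer is independent of $u$. The elements of $\mathfrak k$ of weight $w$ have the form $y^w\psi(xy)$ if $w\ge0$, and $x^{|w|}\psi(xy)$ if $w<0$. Here $\psi$ ranges over a finite-dimensional space $\Psi_w$ of polynomials with coefficients in $\mathfrak g\otimes\R$. The operator $\partial_x\partial_y$ induces a nilpotent operator $\nabla$ on $\Psi_w$, given by $\nabla z^n=n(n+|w|)z^{n-1}$. Therefore
\[
\psi(z)=(U_z\psi)(0),\qquad\text{where}\quad U_z:=\sum_{n\ge0}\frac{|w|!\,z^n}{n!\,(n+|w|)!}\nabla^n.
\]
The operator $U_z$ is unipotent, so it maps $\Psi_w$ onto itself. Hence $V_w:=\{\psi(z):\psi\in\Psi_w\}$ is the same space for every $z\in\R$. Taking $z=u\gamma$, we get
\[
\pi_u(\mathfrak k)=\sum_{w\ge0}\big\{(b^wY)_{(a,b)\in P}:Y\in V_w\big\}+\sum_{w<0}\big\{(a^{|w|}Y)_{(a,b)\in P}:Y\in V_w\big\}.
\]
This does not depend on $u$, and it contains the diagonal copy of $V_0$.

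Next we show that the supports of the measures $\lambda_u$ intersect. By translation invariance, $\omega(v)$ has the same law $\nu$ for every $v$. Taking $v=0$ shows that $\nu$ is homogeneous with stabilizer $\exp V_0$. Since $g$ is a polynomial in $xy$, the point of $\supp\lambda_u$ represented by $\pi_u(g)$ is diagonal. Its common coordinate lies in $\supp\nu$, on which $\exp V_0$ acts minimally. Hence $\supp\lambda_u$ contains the whole diagonal copy of $\supp\nu$.

The supports of the $\lambda_u$ are thus intersecting minimal sets for one group, so they coincide. By unique ergodicity, so do the measures.
\end{proof}

\section{Proof of Theorem \ref{thm:A} and its corollary}\label{sec:A}

\subsection{Uniformity of recurrence}

\begin{lemma}\label{lem:unif}
Let $P\subseteq\Z^2$ satisfy (i), and let $\delta>0$. There are a finite set $R\subseteq\Q_{>0}$ and $c>0$ with the following property. If $\nu$ is a translation-invariant probability measure on $\{0,1\}^{\Q^2}$ with $\nu\{x:x(0)=1\}\ge\delta$, then for some $t\in R$,
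\[
\nu\{x:x(t\cdot v)=1\text{ for all }v\in P\}\ge c.
\]
\end{lemma}

\begin{proof}
On $X=\{0,1\}^{\Q^2}$, put $(T_vx)(z)=x(z+v)$ and $(M_tx)(z)=x(t^{-1}\cdot z)$. The set $A=\{x:x(0)=1\}$ is invariant under $M_t$.

Let $(R_n)$ be a F{\o}lner sequence in $\Q_{>0}$. If the lemma is false, choose a counterexample $\nu_n$ for $R=R_n$ and $c=1/n$. Let $\mu$ be a weak-$^*$ limit point of $\avg_{t\in R_n}(M_t^{-1})_*\nu_n$. Then $(X,\mu)$ is a Lorentz system, $\mu(A)\ge\delta$, and $\mu(\bigcap_{v\in P}T_v^{-1}A)=0$.

Apply Theorem \ref{thm:B} with $u=n^2$, followed by \eqref{eq:inv} with $t=1/n$. This gives
\[
\mu\Big(\bigcap_{v\in P}T_{nv}^{-1}A\Big)=0\qquad\text{for every }n\in\N.
\]
But the multiple recurrence theorem for commuting transformations \cite{fk} says that one of these measures is positive.
\end{proof}

\subsection{The equivalences}

\begin{proof}[Proof of Theorem \ref{thm:A}]
(i) $\Rightarrow$ (iv). Take $R$ and $c$ from Lemma \ref{lem:unif}. Choose $q\in\N$ so that $q\tau$ and $q/\tau$ are integers for all $\tau\in R$, and put $N:=q^2$. Given $T$, $A$, and $n$, consider the stationary process
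\[
\mathbf 1_A\circ T_{(nqa,qb)},\qquad(a,b)\in q^{-1}\Z^2.
\]
Extend it to a stationary process on $\Q^2$ by placing independent copies on the cosets of $q^{-1}\Z^2$. Let $\tau\in R$ be given by Lemma \ref{lem:unif}. Then $s=nq\tau$ and $t=q/\tau$ have the required properties.

(iv) $\Rightarrow$ (iii). The Furstenberg correspondence principle (see \cite[Section 5.2]{ack}) gives a system and a set $A$ with $\mu(A)=d^*(E)$ and $d^*(\bigcap_{v\in F}(E-v))\ge\mu(\bigcap_{v\in F}T_v^{-1}A)$ for every finite $F$. Apply (iv) to this set.

(iii) $\Rightarrow$ (ii). Some color class has upper Banach density at least $1/r$.

(ii) $\Rightarrow$ (i). We use a quadratic coloring, as in \cite{egmrss,kovac}. If (i) fails, then the function $ab$ on $P$ is not a rational linear combination of $1$, $a$, and $b$. So there are integers $n_v$, indexed by $v=(a_v,b_v)\in P$, with
\begin{equation}\label{eq:obstruction}
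\sum_vn_v=\sum_vn_va_v=\sum_vn_vb_v=0,\qquad d:=\sum_vn_va_vb_v\ne0.
\end{equation}
Let $r:=4\sum_v|n_v|$, and divide $\R/\Z$ into $r$ equal intervals. Given $N$, color $(x,y)$ by the interval containing $xy/(2Nd)$. For any copy $\{(x_v,y_v)\}$ of scale $N$, \eqref{eq:obstruction} gives
\[
\sum_vn_v\frac{x_vy_v}{2Nd}=\frac12.
\]
For a monochromatic copy, the left side would be within $1/4$ of an integer, since $\sum_vn_v=0$. So (ii) fails for this $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mink}]
After a rational linear change of coordinates and a dilation, we may assume that the form is $xy$ and that $F=P\subseteq\Z^2$. The condition on $F$ becomes (i), since a rational linear system with a real solution has a rational one.

Suppose (i) holds. Given an $r$-coloring of $\R^2$, take $N$ from (ii) and pull the coloring back to $\Z^2$ by $(x,y)\mapsto(x/N,y)$. We obtain a monochromatic translate of $\{(a/t,tb):(a,b)\in P\}$ for some $t$. This is an isometric image of $P$.

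If (i) fails, take $n_v$ and $d$ as in \eqref{eq:obstruction}. Composing with an affine isometry changes the function $xy$ by an affine function. Hence $\sum_vn_vx_vy_v=d$ on every isometric image of $P$. The coloring in the preceding proof, taken with $N=1$ on all of $\R^2$, has no monochromatic image.
\end{proof}

The same coloring gives a necessary condition in every dimension, and we close by asking whether it remains sufficient.

\begin{question}
Let $d\ge3$, and let $P\subseteq\Z^d$ be finite. Suppose that, on $P$, the function $x_1\cdots x_d$ is a linear combination of the other squarefree monomials. For every $\delta>0$, is there an $N$ such that every subset of $\Z^d$ of upper Banach density at least $\delta$ contains a translate of $\operatorname{diag}(t_1,\dots,t_d)P$ for some $t_i\in\N$ with $t_1\cdots t_d=N$?
\end{question}

\end{document}
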